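\documentclass[a4paper,12pt]{article}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bq}{/\!\!/}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ov}{\overline}

\begin{document}

\begin{center}
\textbf{Infinitely many positively curved simply connected biquotients\\ in dimension 11}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We construct metrics of positive sectional curvature on an infinite family of circle quotients of $S^5\times S^7$. In particular, compact simply connected positively curved manifolds of dimension $11$ realize infinitely many homotopy types.
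\end{abstract}

\section{Introduction}

A biquotient $G\bq H$ is the orbit space of a free action of a closed subgroup $H\subseteq G\times G$ on a compact Lie group $G$ by left and right translations. Every biquotient is non-negatively curved \cite{On}, and a main reason for classifying them is to find candidates for positive curvature. In dimension $5$, DeVito \cite{DV} showed that the inhomogeneous reduced simply connected biquotients are all circle quotients of $S^3\times S^3$. This paper concerns the analogous quotients of $S^5\times S^7$.

Apart from the rank one symmetric spaces, the classical simply connected examples of positive curvature lie in dimensions $6$, $7$, $12$, $13$ and $24$. See \cite{Ber}, \cite{Wa}, \cite{AW}, \cite{Es}, \cite{Baz}, \cite{De} and \cite{GVZ}. Infinitely many occur only in dimension $7$, by Aloff and Wallach \cite{AW} and Eschenburg \cite{Es}, and in dimension $13$, by Bazaikin \cite{Baz}.

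Recent preprints have added a number of examples. Brendle and Hung \cite{BH} found positive curvature on $S^2\times S^2$, and Guo, Fang and Lu \cite{GFL1}, \cite{GFL2} did so on $S^2\times S^3$ and $S^3\times S^3$. See \cite{Prod} for more on products of spheres, and \cite{HLY} and \cite{GG} for exotic spheres. Ottenburger \cite{Ot} obtained infinitely many $5$-manifolds, all covered by $S^2\times S^3$. To our knowledge, $7$ and $13$ have remained the only dimensions in which infinitely many simply connected examples are known.

For relatively prime integers $0<p<q$, let $M_{p,q}$ be the quotient of $S^5\times S^7\subseteq \C^3\times\C^4$ by the free circle action
$$w\ast(z,y)=\big(w^qz,\ (w^py_1,\,w^py_2,\,w^py_3,\,w^{2q-p}y_4)\big).$$
This is a biquotient of $SU(3)\times SU(4)$. We prove

\begin{theorem}\label{ThmA}
Every $M_{p,q}$ admits a Riemannian metric of positive sectional curvature.
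\end{theorem}

These manifolds are simply connected and have $H^6(M_{p,q};\Z)\cong\Z/q^3\Z$. Hence, we obtain

\begin{theorem}\label{ThmB}
There are infinitely many homotopy types of compact simply connected $11$-manifolds with positive sectional curvature.
\end{theorem}

We view $M_{p,q}$ as a lens space bundle over $\C P^2$ and construct a non-negatively curved metric whose zero curvature planes are exactly the tangent planes of two small families of flat tori. This metric is the main new ingredient. It comes from a non-abelian connection, together with a fiber metric which is not quite parallel. Curvature conditions for metrics of this general kind go back to Chaves, Derdzinski and Rigas \cite{CDR} and Tapp \cite{Ta}.

As in \cite{BH}, the flat tori are then removed by a perturbation. Here we use three ideas from dimensions $4$ and $5$. The first, due to Guo, Fang and Lu \cite{GFL1}, is to shrink a circle action and perturb by a tensor which varies along its orbits. The second, due to Ottenburger \cite{Ot}, is to build this tensor by interpolating between Codazzi tensors and to correct it at second order using two moment conditions. Propositions \ref{criterion}, \ref{match} and \ref{second} adapt his arguments. In our setting, the available tensors come from functions on a $5$-manifold, while the tori form a $7$-dimensional family, and we cannot improve every torus directly. We therefore use a third idea, due to Fang and Wu \cite{FW}: a further Cheeger deformation makes the flats drift through the family of tori, so that an improvement on average is enough. No result of these preprints is assumed below.

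The paper is organized as follows. Section 2 describes the manifolds, reduces Theorem \ref{ThmB} to Theorem \ref{ThmA}, and recalls two curvature facts. Section 3 constructs the non-negatively curved metric. Section 4 reduces Theorem \ref{ThmA} to an inequality for two tensors along the flat tori, and Section 5 solves that inequality.

\section{Preliminaries and Reductions}

Fix $p$ and $q$ and write $M=M_{p,q}$. The next proposition shows that Theorem \ref{ThmB} follows from Theorem \ref{ThmA}.

\begin{proposition}
The manifold $M$ is simply connected and $H^6(M;\Z)\cong \Z/q^3\Z$.
\end{proposition}

\begin{proof}
There is a homotopy fibration $S^5\times S^7\to M\to \C P^\infty$, so $\pi_1(M)=0$. If $e$ generates $H^2(\C P^\infty)$, the generator of $H^5(S^5)$ transgresses to the Euler class $q^3e^3$. No other differential affects total degree $6$.
\end{proof}

Give $B=\C P^2$ the Fubini-Study metric with $1\leq\sec\leq 4$, and regard its tangent bundle $T$ as a Hermitian bundle of rank $2$. Let
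$$V=\C\oplus T\oplus\Lambda^2T,$$
with elements written $x=(x_0,x_T,x_3)$. Set $n=-p-q$ and $\ell=n/q$, so that
\begin{equation}\label{signs}
\ell+1<0<\ell+2.
\end{equation}
Consider the pairs $(z,x)$ with $z\in S^5$ and $x$ a unit vector of $V$ over $[z]$, and let $S^1$ act by $w\ast(z,x)=(w^qz,w^nx)$. By the Euler sequence, $V$ is smoothly isomorphic to $\mathcal O(1)^{\oplus 3}\oplus\mathcal O(3)$. So, this is the action on $S^5\times S^7$ with weights $(q,q,q;-p,-p,-p,2q-p)$. Conjugating three coordinates identifies its quotient with $M$.

Thus $\pi:M\to B$ is a bundle with fiber $S^7/\Z_q$. Locally it is the unit sphere bundle of $V\otimes E$ modulo the $q$th roots of unity, where $E$ is a $q$th root of $\mathcal O(n)$. Let $\nabla$ be the connection induced by the Levi-Civita and Hopf connections. We suppress $E$ from the notation. Its only effect is to add $\ell$ times the curvature of $\mathcal O(1)$ to the curvature of $V$.

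The group $SU(3)$ and complex conjugation act on $M$ and preserve $\nabla$. Scalar multiplication on $V$ gives a free action of the circle $S^1/\Z_q$ which commutes with $SU(3)$. We denote its generating vector field, with period $2\pi$, by $K$.

\bigskip

It will be convenient to work with cometrics, that is, inner products on $T^\ast M$. For a cometric $\gamma$ and covectors $a,b$ with dual vectors $A,B$, we write $k_\gamma(a,b)=R(A,B,B,A)$ for the unnormalized sectional curvature.

\begin{proposition}\label{cheeger}(Cheeger \cite{Ch})
Suppose a compact group $G$ acts preserving $\gamma$. Let $\zeta_j^\ast$ be the action fields of an orthonormal basis for a bi-invariant metric on $G$, and set $\gamma'=\gamma+\sum(\zeta_j^\ast)^2$. Then $k_{\gamma'}(a,b)\geq k_\gamma(a,b)$ for all $a,b$.
\end{proposition}

Indeed, this is O'Neill's formula for the Riemannian submersion $(M,\gamma)\times G\to (M,\gamma')$. We also need the following formula from \cite{MMM}.

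\begin{theorem}\label{mario}(Micheli, Michor, Mumford)
If the $1$-forms $a$ and $b$ have constant coefficients in some coordinate system, then
\begin{align*}
k_\gamma(a,b)={}&\tfrac12\big(AA|b|^2-(AB+BA)\langle a,b\rangle+BB|a|^2\big)\\
&+\tfrac14\big(\big|d\langle a,b\rangle\big|^2-\big\langle d|a|^2,d|b|^2\big\rangle\big)-\tfrac34\big|[A,B]\big|^2 .
\end{align*}
\end{theorem}

\section{\texorpdfstring{Non-negative curvature on $(S^5\times S^7)/S^1$}{Non-negative curvature}}

For $X\in T$, let $a(X)$ be the endomorphism of $V$ which sends $1$ to $2X$, sends $Y\in T$ to $X\wedge Y$, and kills $\Lambda^2T$. Set $S(X)=a(X)-a(X)^\ast$. For a small $\lambda>0$, we use the unitary connection
$$D_X=\nabla_X+\lambda S(X).$$
Since $S$ and the curvature $R$ of $\nabla$ are $\nabla$-parallel, the curvature $\Omega$ of $D$ satisfies
\begin{equation}\label{Omega}
\Omega(X,Y)=R(X,Y)+\lambda^2[S(X),S(Y)],\qquad D_X\Omega=\lambda[S(X),\Omega].
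\end{equation}

A vector $v$ tangent to the fiber at $x$ determines a Hermitian endomorphism $\eta=\eta(x,v)$ by requiring that $\re\langle iHx,v\rangle=\tr(H\eta)$ for all Hermitian $H$. We write $\Omega_\eta=\tr(-i\Omega\eta)$, and similarly for $R$ and $D_X\Omega$. If $v$ is a unit vector for the round metric, then $u_\pm=(x\mp iv)/2$ are Hermitian orthogonal, $|u_+|^2+|u_-|^2=1$, and
\begin{equation}\label{eta}
\eta=u_+u_+^\ast-u_-u_-^\ast .
\end{equation}

Given a unit vector $X\in T$, choose a unitary frame $e_0=1$, $e_1=X$, $e_2\in T$, $e_3=e_1\wedge e_2$. In this frame,
$$S(X)=\diag\left(\begin{bmatrix}0&-2\\2&0\end{bmatrix},\begin{bmatrix}0&-1\\1&0\end{bmatrix}\right).$$
For any Hermitian matrix $\eta=(\eta_{jk})$, put
\begin{gather*}
r_1=\eta_{00}+\eta_{11},\quad r_2=\eta_{22}+\eta_{33},\quad w_1=\eta_{11}-\eta_{00},\quad w_2=\eta_{33}-\eta_{22},\\
\omega=(\ell+1)r_1+(\ell+2)r_2+w_1+w_2 .
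\end{gather*}
We have $R(X,iX)=-2i\diag(\ell,\ell+2,\ell+1,\ell+3)$. For a unit vector $Y\in\C e_2$, the only nonzero entries of $R(X,Y)$ are in positions $12$ and $21$, and they have modulus $1$. It follows that
\begin{equation}\label{Reta}
\tfrac14|R_\eta(X,\cdot)|^2=\omega^2+|\eta_{21}|^2 .
\end{equation}

Dots will denote derivatives along the linear flow $\dot\eta=-[S(X),\eta]$. Run at speed $\lambda$, this is $D$-parallel transport along the geodesic with velocity $X$, written in a $\nabla$-parallel frame. Let
$$\mathcal K=\{\eta:\ \dot\eta=0,\ \omega=0\}.$$
The group $U(2)$ acts on $\eta$ by changing the frame $e_1,e_2$. An invariant quadratic form is thus independent of $X$ and defines a $\nabla$-parallel form over $B$.

\begin{proposition}\label{F}
There is a quadratic form $F$ on Hermitian matrices, invariant under $U(2)$ and complex conjugation, such that $\omega^2+|\eta_{21}|^2+\frac12\ddot F$ is positive semidefinite with kernel $\mathcal K$.
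\end{proposition}

\begin{proof}
The functions $r_1$, $r_2$ and $|\eta_{10}|^2+w_1^2/4$ are constant along the flow. We also have $\ddot w_1=-16w_1$, $\ddot w_2=-4w_2$, and
\begin{align*}
\dot\eta_{20}&=\eta_{30}+2\eta_{21},& \dot\eta_{21}&=\eta_{31}-2\eta_{20},\\
\dot\eta_{30}&=2\eta_{31}-\eta_{20},& \dot\eta_{31}&=-\eta_{21}-2\eta_{30}.
\end{align*}
Set $\nu=\eta_{11}-\eta_{22}$ and $m_j=w_j-\omega$. Each of $m_1$, $m_2$ and $\omega-\nu/2$ is a combination of $\eta_{00}$, $\eta_{11}+\eta_{22}$ and $\eta_{33}$. Therefore the forms
\begin{align*}
F_0&=\nu^2+4|\eta_{21}|^2+\tfrac43(\omega-\nu/2)^2,\\
F_1&=|\eta_{10}|^2+|\eta_{20}|^2+4m_1^2+m_1m_2-m_2^2
\end{align*}
are invariant. Note that $F_0=\omega^2+4|\eta_{21}|^2+\frac43(\nu-\omega/2)^2$ and that $\nu-\omega/2$ is a combination of $r_1$ and $r_2$. So, up to constants of the motion, $F_0$ and $F_1$ are quadratic in $\omega,w_1,w_2,\eta_{20},\eta_{21}$. These functions and their derivatives vanish on $\mathcal K$. Hence $\ddot F_0$ and $\ddot F_1$ descend to the quotient by $\mathcal K$, where we now work.

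On the subspace $W_0=\{\omega=\eta_{21}=0\}$, we have $\ddot F_0=2\dot\omega^2+8|\dot\eta_{21}|^2\geq 0$. Its kernel $W_1\subseteq W_0$ is given by $\dot w_2=-\dot w_1$ and $\eta_{31}=2\eta_{20}$. On $W_1$,
$$m_j=w_j,\quad \dot m_1=-\dot m_2=\dot w_1,\quad \ddot m_1=4w_2,\quad \ddot m_2=16w_1,$$
while $\dot\eta_{20}=\eta_{30}$ and $\ddot\eta_{20}=3\eta_{20}$. This gives
$$\ddot F_1=24w_1^2+4w_2^2+\tfrac72\dot w_1^2+6|\eta_{20}|^2+2|\eta_{30}|^2$$
on $W_1$, which is positive definite modulo $\mathcal K$.

If a quadratic form is positive definite on the kernel of a semidefinite one, then adding a large multiple of the latter makes it positive definite. So $C\ddot F_0+\ddot F_1$ is positive definite on $W_0/\mathcal K$ for large $C$. For the same reason, $F=c(CF_0+F_1)$ works for small $c>0$.
\end{proof}

For small $\epsilon>0$, define a metric $g$ on $M$ as follows. The projection $\pi$ is a Riemannian submersion, its horizontal spaces are those of $D$, and the cometric of the fiber is
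$$\epsilon^{-2}|v|^2+\lambda^{-2}F(\eta(x,v)).$$
Here, the round metric is used both for $|v|$ and to identify vectors with covectors. This metric is invariant under $SU(3)$, $K$ and conjugation.

Take a unit speed geodesic of $B$, with parameter $s$ and velocity $X$, and a $\nabla$-parallel frame $e_j$ as above. For a constant $\theta$, the formulas
\begin{equation}\label{tori}
x=e^{i\theta}(\cos\phi\, e_0+\sin\phi\, e_1)\quad\text{and}\quad x=e^{i\theta}(\cos\phi\, e_3+\sin\phi\, e_2)
\end{equation}
define immersed tori in $M$ with coordinates $(s,\phi)$. We call these the first and second family, and let $Z$ be the set of all their tangent planes.

\begin{proposition}\label{flat}
The tori \eqref{tori} are totally geodesic and orthogonal to $K$. Their metrics have constant coefficients in $(s,\phi)$, depending only on the family.
\end{proposition}

\begin{proof}
Using $SU(3)$ and $K$, we may assume that the geodesic lifts to $z=(\cos s,\sin s,0)$ and that $x$ is real. The circle $\diag(w,w,w^{-2})$ fixes the projective line through this geodesic. It acts on $V$ with weight $0$ on $e_0,e_1$ and weight $-3$ on $e_2,e_3$. Combining it with a suitable multiple of $K$, we get a circle of isometries with a $5$-dimensional fixed component containing the torus. Within this component, the torus is a component of the fixed set of conjugation. So it is totally geodesic.

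The $D$-horizontal lift of $X$ is $\partial_s-2\lambda\partial_\phi$ for the first family and $\partial_s+\lambda\partial_\phi$ for the second. Now let $v=\partial_\phi$. For the first family, the only nonzero coordinate of $\eta$ is $\im\eta_{10}$, so $dF_\eta$ is a multiple of $d\im\eta_{10}$. The corresponding Killing field of the fiber is the real rotation of $e_0,e_1$, which equals $v$ at $x$. For the second family, $dF_\eta=0$. In both cases, $g(v,\cdot)$ is a constant multiple of the round $\langle v,\cdot\rangle$ on the fiber. The remaining claims follow.
\end{proof}

\begin{proposition}\label{nonneg}
If $\lambda$ is sufficiently small, and then $\epsilon$ is sufficiently small, there is $c>0$ such that $\sec_g(\Pi)\geq c\operatorname{dist}(\Pi,Z)^2$ for every $2$-plane $\Pi$.
\end{proposition}

\begin{proof}
Fix $\lambda$. The fiber metric is $\epsilon^2$ times a metric which depends smoothly on $\epsilon^2$ and is round for $\epsilon=0$. In orthonormal frames, O'Neill's integrability tensor is $O(\epsilon)$ and the second fundamental form of the fibers is $O(\epsilon^2)$. Horizontal derivatives preserve these orders, while a vertical derivative costs a factor $\epsilon^{-1}$. Writing $h$ and $v$ for horizontal and vertical arguments, O'Neill's equations \cite{On} give
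\begin{gather*}
R_{hhhh}=R^B+O(\epsilon^2),\qquad R_{vvvv}=\epsilon^{-2}R^{S^7}+O(1),\\
R_{hhhv}=O(\epsilon),\qquad R_{hvvv}=O(\epsilon),\qquad R_{hhvv}=O(1).
\end{gather*}
Further, $R_{hvhv}$ is the sum of an $O(\epsilon^2)$ term and an $O(1)$ term which is skew in both the horizontal and the vertical pair. Each $O(\epsilon^j)$ here is $\epsilon^j$ times a tensor smooth in $\epsilon$.

Let $\Pi_h$ and $\Pi_v$ be the purely horizontal and purely vertical parts of the unit bivector of $\Pi$. The skew term contributes $O(|\Pi_h||\Pi_v|)$, so
$$\sec_g(\Pi)\geq\tfrac12|\Pi_h|^2+\tfrac12\epsilon^{-2}|\Pi_v|^2-C\epsilon^2 .$$
Thus, we need only consider planes with $|\Pi_h|=O(\epsilon)$ and $|\Pi_v|=O(\epsilon^2)$. Diagonalizing the horizontal part of $g$ on such a plane, we find a basis
$$X+\epsilon v',\qquad \epsilon^{-1}v+\epsilon Y.$$
Here $X$ is a unit horizontal vector, $v$ is vertical of round length $1$, and the horizontal vector $Y\perp X$ and the vertical vector $v'\perp v$ are bounded, the latter in the round metric. In the variables $(X,x,v,Y,v')$, the unnormalized curvature divided by $\epsilon^2$ extends smoothly to $\epsilon=0$, with value
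\begin{equation}\label{limit}
\tfrac14|\Omega_\eta(X,\cdot)|^2+\tfrac12\ddot F(\eta)\pm(D_X\Omega)_\eta(X,Y)+R^B(X,Y,Y,X)+|v'|^2 .
\end{equation}
The sign, which depends on conventions, will not matter. All terms but the second are those of a connection metric with round fibers. The second is the derivative of the second fundamental form in O'Neill's formula for vertizontal curvature. To leading order, that term is $-\frac12$ times the second derivative of the squared length of the $D$-parallel field $\epsilon^{-1}v$, and this squared length is $1-\epsilon^2\lambda^{-2}F(\eta)+O(\epsilon^4)$.

Regard \eqref{limit} as a quadratic form in $(\eta,Y,v')$. By \eqref{Omega} and \eqref{Reta}, both $\Omega_\eta(X,\cdot)$ and $(D_X\Omega)_\eta$ vanish for $\eta\in\mathcal K$, so the form descends to the quotient by $\mathcal K$. By Proposition \ref{F}, it is positive definite there for $\lambda=0$, and hence for small $\lambda$. Fix such a $\lambda$.

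We next determine when $\eta(x,v)\in\mathcal K$. Such an $\eta$ is diagonal in the eigenbasis of $S(X)$, and $(\ell+1)r_1+(\ell+2)r_2=0$. By \eqref{signs}, the block traces $r_1$ and $r_2$ either have the same sign or both vanish. By \eqref{eta}, $\eta$ has at most one positive and at most one negative eigenvalue. Hence $r_1=r_2=0$ and $\eta$ is supported in one block. Then $u_\pm$ are eigenvectors of that block of equal length. This says exactly that $x$ is given by \eqref{tori} and $v=\pm\partial_\phi$. So, the zero set of \eqref{limit} is the compact submanifold corresponding to $Z$.

This zero set is nondegenerate. Indeed, for fixed $X$, the map $(x,v)\mapsto\eta$ is, near a zero, a submersion onto the manifold of Hermitian matrices with eigenvalues $(r,r-1,0,0)$, $0<r<1$. A tangent vector to this manifold has zero compression to the block $\ker\eta$. If it also lies in $\mathcal K$, then both of its block traces vanish, so it is a multiple of $\eta$. Since $\eta$ itself is not tangent to the manifold, the vector is $0$. Thus, the Hessian of \eqref{limit} is positive definite normal to its zero set.

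Finally, for every small $\epsilon>0$, the curvature and its differential vanish on this same submanifold. This follows from Proposition \ref{flat}, the Codazzi equation and the second Bianchi identity. The claim now follows from $C^2$ convergence to \eqref{limit}.
\end{proof}

\begin{remark}
The summand $\Lambda^2T$ is what makes \eqref{signs} possible. For the bundle $\C\oplus T$, both block traces would have the coefficient $\ell+1$ in $\omega$, and there would be further zero curvature planes with $u_+$ and $u_-$ in different blocks.
\end{remark}

The metric $g$ is fixed from now on.

\section{A criterion for positive curvature}

We first parametrize $Z$. Let $L_1$, $L_2$ and $L'$ be the submanifolds of $M$ where $x$ lies in $\C$, $\Lambda^2T$ and $T$, respectively. Then $L_i=S^5/\Z_{d_i}$, with $d_1=p+q$ and $d_2=2q-p$, and $K$ generates its Hopf action. Let $U_i$ be the space of pairs $u=(\sigma,X)$, where $\sigma\in L_i$ and $X$ is a unit vector at $\pi(\sigma)$. Equivalently, $U_i$ is the bundle of unit horizontal vectors of $L_i$. For $i=1$, put $\sigma'=\sigma X$. For $i=2$, let $\sigma'$ be the vector Hermitian orthogonal to $X$ with $X\wedge\sigma'=\sigma$. In both cases $\sigma'\in L'$. Define
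$$j_i:U_i\times\R\to M,\qquad j_i(u,\phi)=\cos\phi\,\sigma+\sin\phi\,\sigma'.$$
Let $\partial_s$ generate the geodesic flow of $U_i$. Its orbits are the images of horizontal great circles of $S^5$, and we write $\ov\psi$ for the mean of a function $\psi$ over them. The map $j_i$ carries $\partial_s$ and $\partial_\phi$ to the coordinate fields of the $i$th family of tori. All of $Z$ is obtained with $\phi\in I=[0,\pi/2]$. The two families will be treated in the same way, so we often omit $i$.

A symmetric $2$-tensor $h$ on $M$ gives three functions $h_{ss},h_{s\phi},h_{\phi\phi}$ on each $U\times I$. We say $h$ is \emph{Codazzi} if
$$\partial_\phi h_{ss}=\partial_sh_{s\phi}\quad\text{and}\quad\partial_\phi h_{s\phi}=\partial_sh_{\phi\phi}$$
for both families. Let $\alpha=g(\partial_s,\partial_s)$ and $\beta=g(\partial_s,\partial_\phi)/\alpha$, and put
\begin{align*}
\Lambda(h)&=\partial_\phi^2h_{ss}-2\partial_s\partial_\phi h_{s\phi}+\partial_s^2h_{\phi\phi},\\
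\Delta(h)&=(Kh_{s\phi})^2-(Kh_{ss})(Kh_{\phi\phi}),\\
\widehat h&=h_{\phi\phi}-2\beta h_{s\phi}+\beta^2h_{ss}.
\end{align*}

For $u\in U$, let $\xi=\xi_u\in\mathfrak{su}(3)$ rotate the great circle of $u$ with unit speed and vanish on its Hermitian orthogonal complement. Normalize the bi-invariant metric so that $|\xi|=1$, and let $\pr:\mathfrak{su}(3)\to\mathfrak{so}(3)$ be the orthogonal projection. The \emph{drift} is the vector field
$$\Theta_u=\alpha\,(\pr\xi_u)^\ast$$
on $U$. It commutes with $\partial_s$, $\partial_\phi$ and $K$, and $\pr\xi$ is constant along its orbits.

Let $\zeta_1,\zeta_2,\zeta_3$ be an orthonormal basis of $\mathfrak{so}(3)$. For $t,\tau\geq0$, consider the Cheeger deformation
$$\gamma_{t,\tau}=g^{-1}+tK^2+\tau\sum(\zeta_j^\ast)^2 .$$
We identify $Z$ with the set of covector planes spanned by $a=g(\partial_s,\cdot)$ and $b=g(\partial_\phi,\cdot)$, and write $h^\sharp$ for $h$ with both indices raised by $g$.

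\begin{proposition}\label{first}
On $Z$, we have $k_{\gamma_{t,\tau}}(a,b)=0$. The derivative of $k(a,b)$ at $\gamma_{t,\tau}$ in the direction $h^\sharp$ equals $\frac12\Lambda(h)$ if $\tau=0$. If $h$ is Codazzi, it equals $\frac12\tau^2\Theta^2\widehat h$ for every $\tau$.
\end{proposition}

\begin{proof}
We first compute the momenta of $a$ and $b$. The tangential part of a Killing field along a totally geodesic flat torus is parallel. So the functionals $\zeta\mapsto a(\zeta^\ast)$ and $\zeta\mapsto b(\zeta^\ast)$ on $\mathfrak{su}(3)$ are constant along each torus. Since $\xi^\ast=\partial_s$ there, they are dual to elements which commute with $\xi$. The centralizer of $\xi$ is spanned by $\xi$ and an orthogonal element conjugate to $\diag(i,i,-2i)$, whose action field along the torus is a multiple of $K$. As $a(K)=b(K)=0$, we conclude that
$$a(\zeta^\ast)=\alpha\langle\xi,\zeta\rangle,\qquad b(\zeta^\ast)=\alpha\beta\langle\xi,\zeta\rangle .$$
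Hence, the $\gamma_{t,\tau}$-duals of $a$ and $b$ are the images under $j$ of the commuting fields
$$A=\partial_s+\tau\Theta,\qquad B=\partial_\phi+\tau\beta\Theta .$$

The three summands of $\gamma_{t,\tau}$ Poisson commute, so the geodesic flow is the composition of their flows. On a covector $c_1a+c_2b$, the first is the flow of $c_1\partial_s+c_2\partial_\phi$, the second is trivial, and the third is the flow of $\tau(c_1+\beta c_2)\Theta$. Thus every integral curve of $c_1A+c_2B$ maps to a geodesic. The inner products of $A$ and $B$ are constant along these curves. So, the integral surfaces of $A$ and $B$ map to totally geodesic flats, which proves the first claim.

Adding $\mu h^\sharp$ to the cometric changes the metric coefficients of such a flat by $-\mu(h_{ss},h_{s\phi},h_{\phi\phi})+O(\mu^2)$, and makes its second fundamental form $O(\mu)$. The change in the duals of $a$ and $b$ has no first order effect, because $\gamma_{t,\tau}$ is non-negatively curved. By the Gauss equation, the desired derivative is
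$$\tfrac12\big(B^2h_{ss}-2ABh_{s\phi}+A^2h_{\phi\phi}\big).$$
This expands to
$$\tfrac12\Lambda(h)+\tau\Theta\big(\beta(\partial_\phi h_{ss}-\partial_sh_{s\phi})+\partial_sh_{\phi\phi}-\partial_\phi h_{s\phi}\big)+\tfrac12\tau^2\Theta^2\widehat h,$$
and the first two terms vanish if $h$ is Codazzi.
\end{proof}

\begin{proposition}\label{criterion}
Suppose $h$ and $h'$ are smooth symmetric $2$-tensors on $M$, that $h$ is Codazzi, and that for some $\kappa>0$,
$$Q=\Delta(h)+\kappa\,\Theta^2\widehat h+\Lambda(h')>0$$
on $U_1\times I$ and $U_2\times I$. Then $M$ admits a metric of positive sectional curvature.
\end{proposition}

\begin{proof}
We will use the cometric
$$\gamma=\gamma_{t,\tau}+\mu h^\sharp+\tfrac12t\mu^2h'^\sharp,\qquad \mu=\frac{2\tau^2}{\kappa t},$$
with $t$ large and then $\tau$ small. For now, treat $\mu$ as an independent variable and write $k_\gamma=k_0+\mu k_1+\mu^2k_2+O(\mu^3)$. Below, $C$ denotes constants independent of $t$, while $C_t$ may depend on $t$.

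Fix a plane $\Pi_0\in Z$. Since $K$ is normal to the tori, there are coordinates $x^1,\dots,x^{11}$ near its base point such that $K=\partial/\partial x^{11}$ and such that $x^1$ and $x^2$ have $g$-gradients $\partial_s$ and $\partial_\phi$ along the torus. They can be built from the normal exponential map and the flow of $K$, so they may be taken from a compact family of charts. Nearby covector planes have unique bases
$$a=dx^1+\sum_{j\geq3}a_j\,dx^j,\qquad b=dx^2+\sum_{j\geq3}b_j\,dx^j,$$
and we regard each $k_i$ as a function of $(x^j,a_j,b_j)$. We claim that at $\Pi_0$, for $\tau=0$,
\begin{equation}\label{uniform}
|dk_1|\leq C\qquad\text{and}\qquad k_2\geq\tfrac t4\big(\Delta(h)+\Lambda(h')\big)-C .
\end{equation}

By Proposition \ref{first}, the tensor $h'$ contributes exactly $\frac t4\Lambda(h')$ to $k_2$, so we may assume $h'=0$. We apply Theorem \ref{mario}. Let $A_0,B_0$ be the $g$-duals of $a,b$, and write $h_{ab}=h^\sharp(a,b)$. Then $A=A_0+ta_{11}K+\mu h^\sharp a$, and similarly for $B$. The coefficients of $g$ are killed by $K$, and $tK^2$ changes the inner products of $a$ and $b$ only by constants. Also, the metric
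$$\gamma_{t,0}^{-1}=g-\frac{t\,g(K,\cdot)^2}{1+t\,g(K,K)}$$
is bounded, with all its derivatives, independently of $t$. So we need only examine the terms with an explicit factor of $t$. In $k_1$, these are of the following kinds.

1. The terms $ta_{11}K(A_0h_{bb}-B_0h_{ab})$ and $tb_{11}K(B_0h_{aa}-A_0h_{ab})$.

2. Multiples of $ta_{11}$ or $tb_{11}$ which also contain, as a factor, either $[A_0,B_0]$ or a first derivative of a $g$-inner product of $a$ and $b$.

3. Terms which are quadratic in $ta_{11}$ and $tb_{11}$.

\noindent Now $a_{11}$ and $b_{11}$ vanish at $\Pi_0$. The other factors in 1 vanish there because $h$ is Codazzi and the flow of $K$ permutes the tori. The other factors in 2 vanish because the gradients of $x^1$ and $x^2$ are parallel along the torus. Thus all these terms vanish to second order at $\Pi_0$, which gives the first estimate. In $k_2$, every explicit $t$ is accompanied by $a_{11}$ or $b_{11}$, except in the middle term of Theorem \ref{mario}, where it contributes $\frac t4\Delta(h)$. This proves \eqref{uniform}.

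Let $\Pi$ be a plane at small distance $d$ from $Z$, and let $\Pi_0\in Z$ be a nearest plane. By Propositions \ref{cheeger} and \ref{nonneg}, $k_0(\Pi)\geq cd^2$, with $c>0$ independent of $t$ and $\tau$. By Proposition \ref{first} and our choice of $\mu$, we have $\mu k_1(\Pi_0)=\frac t4\mu^2\kappa\Theta^2\widehat h$. Taylor's theorem and \eqref{uniform} now give
$$k_\gamma(\Pi)\geq cd^2-C\mu d+\mu^2\big(\tfrac t4\min Q-C\big)-C_t(\tau+\mu)(d^2+\mu^2).$$
Fix $t$ so large that the first three terms form a positive definite quadratic form in $(d,\mu)$. Then, for small $\tau>0$, the curvature is positive on a fixed neighborhood of $Z$. Outside this neighborhood, $\gamma_{t,0}$ is positively curved, so $\gamma$ is as well for small $\tau$.
\end{proof}

\section{\texorpdfstring{Positive curvature on $(S^5\times S^7)/S^1$}{Positive curvature}}

It remains to construct $h$ and $h'$. The map $j_i$ embeds $U_i\times(0,\pi/2)$, but it collapses the two ends of $U_i\times I$ onto $L_i$ and $L'$. So, there are smoothness conditions at the ends. Put $\varrho=\phi$ near the first end and $\varrho=\phi-\pi/2$ near the second. We call a smooth field
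$$h_{ss}\,ds^2+2h_{s\phi}\,ds\,d\phi+h_{\phi\phi}\,d\phi^2$$
on $U_i\times I$ \emph{admissible} if, near each end, it is a linear combination of terms
\begin{equation}\label{ends}
\psi\,ds^2,\qquad \psi\,ds\,d\phi,\qquad \varrho\,(\partial_s\psi)\,ds^2,\qquad \varrho^2ds^2,
\end{equation}
where $\psi$ is a smooth function of $\sigma\in L_i$ at the first end, and of $\sigma'\in L'$ at the second.

\begin{proposition}\label{extend}
An admissible field on $U_i\times I$ is induced by a smooth symmetric tensor on $M$ which induces the zero field on the other family.
\end{proposition}

\begin{proof}
Define sections $P_i$ of $\pi^\ast T$ by $P_1=\ov{x}_0x_T$ and $\re\langle P_2,Y\rangle=\re\langle Y\wedge x_T,x_3\rangle$, where the bar denotes conjugation. On the $i$th family, $P_i=\sin\phi\cos\phi\,X$. Thus, near $L_i$ and near $L'$, the smooth section
$$\Xi=\pm\frac{\arcsin(2|P_i|)}{2|P_i|}\,P_i$$
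restricts to $\varrho X$, and $\nabla\Xi$ restricts to $X\,d\phi$ on the tori.

Near $L_i$, let $\vartheta=d\pi$. Near $L'$, let $\vartheta$ be $d\pi$ followed by the projection onto $\C x_T$ if $i=1$, and onto its orthogonal complement if $i=2$. Then $\vartheta$ restricts to $X\,ds$ on the $i$th family. The other family stays away from $L_i$, and $\vartheta$ vanishes on its tori near $L'$.

Extend $\psi$ to a neighborhood of $L_i$ or $L'$ by projecting $x$ to the corresponding summand of $V$ and normalizing. Let $\Xi^h$ be the $\nabla$-horizontal lift of $\Xi$. The terms \eqref{ends} are induced by the smooth tensors
$$\psi|\vartheta|^2,\qquad \psi\re\langle\vartheta,\nabla\Xi\rangle,\qquad d\psi(\Xi^h)|\vartheta|^2,\qquad |\Xi|^2|\vartheta|^2,$$
the second being symmetrized. After cutting these off and subtracting, we are left with a field of compact support in $U_i\times(0,\pi/2)$. This set is embedded in $M$ and is disjoint from the other family, so the field extends.
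\end{proof}

We may therefore work with one family at a time. Write $d=d_i$. Let $\mathcal P$ be the space of real polynomials on $S^5$ whose Fourier components under the Hopf action all have weights in $4d\Z\setminus\{0\}$. These descend to $L_i$, where their $K$-weights are nonzero multiples of $4$. In particular, $K$ is invertible on $\mathcal P$.

\begin{proposition}\label{match}
For each $\psi\in\mathcal P$, there is a smooth function $\psi'$ on $L'$ with $\ov{\psi'}=\ov\psi$ on $U$.
\end{proposition}

\begin{proof}
Fix a projective line in $B$, and let $U^0\subseteq U$ consist of the pairs with $X$ tangent to it. The maps $\sigma$ and $\sigma'$ send $U^0$ onto homogeneous circle bundles over the line, of degrees $\pm d$ and $\pm d'$. Since the tangent and normal bundles of a line have degrees $2$ and $1$, we have $d'=|n+2q|=q-p$ if $i=1$ and $d'=|n+q|=p$ if $i=2$. In both cases, $d'<d$.

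The group $SU(2)$ of the line, together with $K$, acts transitively on $U^0$. So, a function on $U^0$ of $K$-weight $m\in4\Z$ is determined by its pullback to $SU(2)$ under an orbit map. The functions of $\sigma$ correspond to the functions on $SU(2)$ of right weight $\pm md=2e$ under the circle fixing the base point. These are spanned by the matrix coefficients of the spherical harmonics $Y_j^e$ with $j\geq|e|$. Likewise, the functions of $\sigma'$ correspond to $Y_j^{e'}$, where $2e'=\pm md'$. Both $e$ and $e'$ are even, and $|e'|\leq|e|$.

The geodesic flow is right translation by the rotations about an equatorial axis. Averaging therefore replaces $Y_j^e$ by its projection to the zonal harmonic of that axis. This projection is nonzero iff $Y_j^e$ is nonzero on the equator, that is, iff $j+e$ is even. Thus $\ov\psi$ involves only even $j\geq|e|$, and each such component is the mean of a unique function of $\sigma'$ with the same $j$ and $m$.

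This defines $\psi'$ on $\sigma'(U^0)$. As the line varies, these sets are the fibers of a fibration of $L'$. The construction is an $SU(3)$-equivariant linear map between bundles of finite rank over the space of lines, so $\psi'$ is smooth. It is real by uniqueness.
\end{proof}

We do not know how to find two means $\ov\rho_1,\ov\rho_2$ with no common zero. Because of the drift, the following weaker statement is enough.

\begin{proposition}\label{drift}
There are $\rho_1,\rho_2\in\mathcal P$, with $\rho_1$ invariant under $SO(3)$, and a smooth function $N$ on $U$ with $\partial_sN=0$, such that
$$\ov\rho_1^{\,2}+\ov\rho_2^{\,2}+\Theta^2N>0 .$$
\end{proposition}

\begin{proof}
Let $\mathcal C$ be the compact $7$-manifold of oriented horizontal great circles in $S^5$. Means are functions on $\mathcal C$, and $\Theta$ induces a vector field on $\mathcal C$. We start with
$$\rho_1+i\rho_2=(z\cdot z)^{2d},\qquad z\cdot z=z_1^2+z_2^2+z_3^2,$$
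and show that its mean is nonzero at each zero of $\Theta$ in $\mathcal C$. At such a zero, the rotations generated by $\zeta=\pr\xi$ preserve the circle. If $\zeta=0$, then $\xi$ is $i$ times a real symmetric matrix, so has real eigenvectors. In this case, $z\cdot z=e^{i\theta}\cos(2s+s_0)$ along the circle, and its $2d$th power has nonzero mean. If $\zeta\neq0$, then the circle is an orbit of $\zeta$, so $z\cdot z$ is constant on it. Moreover, $z=z_++z_-$, where $z_\pm$ are eigenvectors for the nonzero eigenvalues of $\zeta$. Horizontality gives $|z_+|=|z_-|$, and so $|z\cdot z|=1$.

Hence $(\ov\rho_1,\ov\rho_2)\neq0$ on a closed neighborhood of the zeros of $\Theta$, and this persists under small changes of $\rho_2$. Let $\mathcal C'$ be the closure of its complement. We claim that after such a change, $\ov\rho_2$ does not vanish identically on any $\Theta$-orbit meeting $\mathcal C'$.

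Call two circles equivalent if they differ by orientation and a $4d$th root of unity. The means over finitely many inequivalent circles are linearly independent functionals on $\mathcal P$. For, suppose a combination of the arclength measures annihilates $\mathcal P$. Then its average over the $4d$th roots of unity is invariant under the whole Hopf action. Being supported on finitely many horizontal circles, this average is $0$, so all the coefficients vanish.

The orbit of any point of $\mathcal C'$ is nonconstant, so it passes through $8$ inequivalent circles, say at times $t_1,\dots,t_8$. Evaluating means at these times gives a map $\mathcal C\times\mathcal P\to\R^8$. For a suitable finite dimensional subspace $\mathcal P_0$, this map is a submersion in the $\mathcal P_0$ directions near the given point. Cover $\mathcal C'$ by finitely many such neighborhoods and enlarge $\mathcal P_0$ to serve them all. Since $\dim\mathcal C=7$, Sard's theorem shows that after adding almost any element of $\mathcal P_0$ to $\rho_2$, none of these maps has a zero in its neighborhood. This proves the claim.

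Now $G=\ov\rho_1^{\,2}+\ov\rho_2^{\,2}$ does not vanish identically on any orbit of the flow $\Phi_t$ of $\Theta$ on $U$. By compactness, there is $t_0$ such that
$$G_0=t_0^{-2}\int_{-t_0}^{t_0}(t_0-|t|)\,G\circ\Phi_t\,dt>0$$
everywhere. Set $N=\frac16t_0^{-2}\int_{-t_0}^{t_0}(t_0-|t|)^3\,G\circ\Phi_t\,dt$. Integrating by parts twice gives $\Theta^2N=G_0-G$.
\end{proof}

By the \emph{moments} of a function $Q_0$ on $U\times I$, we mean the two functions
$$\int_I\phi\,\ov{Q_0}\,d\phi\qquad\text{and}\qquad\int_I(\pi/2-\phi)\,\ov{Q_0}\,d\phi$$
on $U$.

\begin{proposition}\label{codazzi}
For every sufficiently small $\kappa>0$, there is an admissible Codazzi field $h$ on $U\times I$ for which both moments of $Q_0=\Delta(h)+\kappa\Theta^2\widehat h$ are positive.
\end{proposition}

\begin{proof}
Take $\rho_1,\rho_2,N$ from Proposition \ref{drift}, let $\psi_j=K^{-1}\rho_j\in\mathcal P$, and take $\psi_j'$ from Proposition \ref{match}. Since $\psi_1$ is $SO(3)$-invariant, $\Theta\ov\psi_1=0$. Let $\partial_s^{-1}$ be the inverse of $\partial_s$ on functions of mean zero, and set
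\begin{align*}
f_0&=\kappa^2\partial_s^{-2}(\psi_1-\ov\psi_1)+\phi\,\partial_s^{-1}(\psi_2-\ov\psi_2),\\
f_1&=\kappa^2\partial_s^{-2}(\psi_1'-\ov\psi_1)+(\phi-\pi/2)\,\partial_s^{-1}(\psi_2'-\ov\psi_2).
\end{align*}
Using a fixed cutoff function of $\phi$, form a function $f$ of mean zero which equals $f_0$ near $\phi=0$ and $f_1$ near $\phi=\pi/2$. Also fix a nonzero smooth function $0\leq\chi(\phi)\leq1$ with support in $(0,\pi/2)$. With subscripts on $f$ denoting derivatives, define
\begin{align*}
h_{ss}&=\kappa^2\ov\psi_1+f_{ss},\\
h_{s\phi}&=\ov\psi_2+f_{s\phi},\\
h_{\phi\phi}&=\chi\,(\kappa^{-1}N-\kappa^{-2}\ov\psi_1)+f_{\phi\phi}.
\end{align*}
This field is Codazzi. Near $\phi=0$, it equals $(\kappa^2\psi_1+\varrho\,\partial_s\psi_2)\,ds^2+2\psi_2\,ds\,d\phi$, and near $\pi/2$ the same holds with $\psi_j'$ in place of $\psi_j$. So it is admissible.

Let $e=\frac12\ov{(Kf_s)^2}$. Integration by parts in $s$ shows that the mean of $(Kf_{s\phi})^2-(Kf_{ss})(Kf_{\phi\phi})$ is $\partial_\phi^2e$. The terms of $Q_0$ which are linear in $f$ have mean zero. Using $K\ov\psi_j=\ov\rho_j$ and $\Theta\ov\psi_1=0$, we get
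$$\ov{Q_0}=\ov\rho_2^{\,2}+\chi\,\ov\rho_1^{\,2}+\chi\,\Theta^2N+\partial_\phi^2e-\kappa\big(\chi\,\ov\rho_1KN+2\beta\Theta^2\ov\psi_2\big).$$
The sum of the first three terms is at least $\chi\,(\ov\rho_1^{\,2}+\ov\rho_2^{\,2}+\Theta^2N)$, so its moments have a positive lower bound independent of $\kappa$. At both ends of $I$, we have $f_s=O(\kappa^2)$, and hence $e$ and $\partial_\phi e$ are $O(\kappa^2)$ there. So, the moments of $\partial_\phi^2e$ are $O(\kappa^2)$. The last term is $O(\kappa)$, and the result follows.
\end{proof}

\begin{proposition}\label{second}
If both moments of a smooth function $Q_0$ on $U\times I$ are positive, then there is an admissible field $h'$ with $Q_0+\Lambda(h')>0$.
\end{proposition}

\begin{proof}
Choose $C>\max|Q_0|$, a smooth function $0\leq\chi_1(\phi)\leq1$ with support in $(0,\pi/2)$, and $\delta>0$. The function
$$Q_1=\chi_1Q_0-C(1-\chi_1)-\delta$$
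is less than $Q_0$ and is constant near the ends. If $\chi_1=1$ on enough of $I$ and $\delta$ is small, its moments are still positive. They then range over a compact subset of the open positive quadrant of $\R^2$. This subset lies in the cone spanned by the moments of two non-negative bump functions $\chi_2(\phi)$ and $\chi_3(\phi)$, supported in $(0,\pi/2)$ close to the two ends. So, there are smooth functions $n_2,n_3\geq0$ on $U$, constant in $s$, such that both moments of
$$Q_2=Q_1-n_2\chi_2-n_3\chi_3$$
vanish. Define
$$h'_{ss}=-\int_0^\phi(\phi-r)\,\ov{Q_2}(\cdot,r)\,dr,\qquad h'_{s\phi}=0,\qquad h'_{\phi\phi}=-\partial_s^{-2}(Q_2-\ov{Q_2}).$$
Since the moments vanish, $h'_{ss}$ and $\partial_\phi h'_{ss}$ vanish at both ends. As $Q_2$ is constant near the ends, $h'$ is a constant multiple of $\varrho^2ds^2$ there, so it is admissible. Finally, $Q_0+\Lambda(h')=Q_0-Q_2>0$.
\end{proof}

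Now choose $\kappa$ small enough that Proposition \ref{codazzi} applies to both families, and apply Proposition \ref{second} to each. Extend the resulting fields by Proposition \ref{extend} and add the extensions from the two families. We obtain smooth tensors $h$ and $h'$ on $M$ which satisfy the hypotheses of Proposition \ref{criterion}. Theorem \ref{ThmA} follows, and with it Theorem \ref{ThmB}.

\end{document}
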